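\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{{\mathbf e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dT}[1]{\lVert #1\rVert_{\T}}

\begin{document}

\title[The critical decay exponent]{The critical decay exponent for localization in the Aubry--Andr\'e model with power-law hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for almost every frequency, the Aubry--Andr\'e operator on $\ell^2(\Z)$ with hopping $|m-n|^{-s}$, $s>1$, is localized at large coupling if and only if $s>2$. For $1<s\leq2$ it has absolutely continuous spectrum at every coupling and every phase. Localization is proved on $\Z^d$ for any hopping with decay exponent $s>2\tau$, where $\tau$ is the Diophantine exponent of the frequency, through quantitative almost reducibility of the dual cocycle. The extended states come from the maximum principle for the fractional Laplacian.
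\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the Aubry--Andr\'e operator with power-law hopping,
\begin{equation}\label{model}
(\mathcal L_{s,\lambda,\alpha,x}u)_m=\sum_{k\neq0}\frac{u_{m-k}}{|k|^{s}}+2\lambda\cos2\pi(x+m\alpha)\,u_m,\qquad m\in\Z.
\end{equation}
Here $x\in\T=\R/\Z$ is the phase, $\alpha$ is the frequency, $\lambda>0$ is the coupling and $s>1$ is the decay exponent. More generally, a real function $V$ on $\T^d$ with summable Fourier coefficients defines the long-range operator
\begin{equation}\label{general}
(L_{V,\alpha,x}u)_m=\sum_{k\in\Z^d}\hat V(k)u_{m-k}+2\cos2\pi(x+\la m,\alpha\ra)\,u_m,\qquad m\in\Z^d.
\end{equation}
Thus $\mathcal L_{s,\lambda,\alpha,x}=\lambda L_{V_s/\lambda,\alpha,x}$, where $V_s(\theta)=\sum_{k\ne0}|k|^{-s}e^{2\pi ik\theta}$.

Power-law hopping describes dipolar excitations and chains of trapped ions. The model \eqref{model} has been studied numerically in \cite{BPWD,Deng}, where mobility edges were observed. With nearest-neighbor hopping, a strong cosine potential localizes all states \cite{J}. The basic question about \eqref{model} is for which $s$ this remains true.

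Let $\dT{t}$ be the distance from $t$ to $\Z$, and let $|k|=|k_1|+\dots+|k_d|$. For $\kappa>0$ and $\tau>d$ we write $\alpha\in{\rm DC}(\kappa,\tau)$, and call $\alpha$ \emph{Diophantine}, if
$$
\dT{\la k,\alpha\ra}\geq\kappa|k|^{-\tau}\quad\text{for all }k\in\Z^d\setminus\{0\}.
$$
Almost every $\alpha$ satisfies such a condition for each $\tau>d$.

Our main result answers the question for almost every frequency.

\begin{Theorem}\label{main}
For almost every $\alpha\in\R$ the following holds.
\begin{enumerate}
\item If $s>2$ and $\lambda$ is large enough, then $\mathcal L_{s,\lambda,\alpha,x}$ has pure point spectrum for almost every $x$.
\item If $1<s\le2$, then $\mathcal L_{s,\lambda,\alpha,x}$ has non-empty absolutely continuous spectrum for every $\lambda>0$ and every $x$. If $\lambda$ is large enough, it also has eigenvalues for almost every $x$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
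For $s\ne2$ we only need $\alpha$ to be Diophantine with every exponent $\tau>1$. This includes the golden mean and, by Roth's theorem, all algebraic irrationals.
\end{Remark}

Other potentials suggest a different threshold. For random potentials with a regular distribution, Aizenman and Molchanov \cite{AM} proved localization at large disorder for all $s>d$. For Lipschitz monotone quasi-periodic potentials, Cao, Shi and Wang \cite{CSW} recently proved it for $s>\tau$; see \cite{Shi} for earlier work. On $\Z$, both classes therefore localize for every $s>1$ (for almost every frequency in the second case). Theorem \ref{main} shows that the cosine does not.

For the cosine with exponentially decaying hopping, localization goes back to Chulaevsky--Dinaburg \cite{CD} and Bourgain--Jitomirskaya \cite{BJ}. For polynomial decay, Cai and Ge \cite{CG} obtained pure point spectrum for almost every phase when $V$ is small in $C^k$, $k\geq D_0\tau$, with $D_0$ a large constant. Shi and Wen \cite{SW}, by multi-scale analysis, and Cai, Lv, Shan and Wang \cite{CLSW}, by reducibility, proved localization for arithmetically specified phases, as well as dynamical localization. To our knowledge, all of these results need a large decay exponent, and extended states at large coupling had not been established for \eqref{model} with any $s>1$.

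The localization part of Theorem \ref{main} holds in every dimension. Let $\mu_x$ be the spectral measure of $L_{V,\alpha,x}$ for the basis vector $\e_0$, and let $\mu_x^{\rm pp}$ be its point part.

\begin{Theorem}\label{loc}
Let $\alpha\in{\rm DC}(\kappa,\tau)$ and let $V:\T^d\to\R$ satisfy
\begin{equation}\label{decay}
|\hat V(k)|\leq\varepsilon(1+|k|)^{-s},\qquad k\in\Z^d.
\end{equation}
\begin{enumerate}
\item If $s>2\tau$ and $\varepsilon\le\varepsilon_0(\kappa,\tau,d,s)$, then for almost every $x$ the operator $L_{V,\alpha,x}$ has an orthonormal basis of eigenfunctions. Each of them satisfies $\sum_m(1+|m|)^\sigma|u_m|<\infty$ for all $\sigma<s-\tau$.
\item If $s>\tau$, $\eta>0$ and $\varepsilon\le\varepsilon_1(\kappa,\tau,d,s,\eta)$, then $\int_\T\mu_x^{\rm pp}(\R)\,dx\geq1-\eta$.
\end{enumerate}
\end{Theorem}

The delocalization part holds under an explicit condition on the frequency.

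\begin{Theorem}\label{ext}
Let $1<s\le2$, and let $\alpha\in\R$ be Diophantine with
\begin{equation}\label{khin}
\liminf_{q\to\infty}\ q^{s/2}(\ln q)\dT{q\alpha}=0.
\end{equation}
For every $\lambda>0$ and every $x$, the maximum of the spectrum of $\mathcal L_{s,\lambda,\alpha,x}$ belongs to its absolutely continuous spectrum.
\end{Theorem}

\begin{Remark}\label{remk}
Condition \eqref{khin} is automatic for $s<2$ by Dirichlet's theorem. For $s=2$ it holds for almost every $\alpha$ by Khinchin's theorem.
\end{Remark}

We now describe the strategy. By Aubry duality, Theorem \ref{loc} is a statement about reducibility of the Schr\"odinger cocycle with the rough potential $V$. We follow the scheme of Cai \cite{Cai}, which refines \cite{CCYZ,Eli92}. One KAM step is made for each analytic approximant of $V$, on slowly shrinking strips. The size of the conjugacy is balanced against the non-normal part of the constant matrix, and the energies that resonate at a given step are located by their rotation number. Almost reducibility in \cite{Cai} requires $V\in C^k$ with $k>14\tau+2$.

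Two changes bring this down to $s>2\tau$. First, we measure the perturbation by the supremum of its Fourier coefficients and the conjugacy by their sum, so that no power of the volume is lost. Second, we keep the constant matrix nearly normal at every step. At Fourier scale $N$, the conjugacy and the small divisors then each cost essentially one factor $N^\tau$.

Theorem \ref{ext} rests on the observation that $V_s$ is the Green function of the fractional Laplacian of order $s$ on the circle. For $s\leq2$ that operator obeys a maximum principle. As a consequence, every low-energy state of the dual operator must visit a site whose phase is close to the cusp of $V_s$. This gives the initial estimate for a multi-scale construction of dual eigenfunctions at an arbitrary coupling. The construction is modeled on the non-resonant part of the arguments of Sinai \cite{Sinai} and Fr\"ohlich--Spencer--Wittwer \cite{FSW}.

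\section{Preliminaries}
The letters $C,c$ denote positive constants that may change from line to line. We write $R_\xi$ for the rotation by the angle $2\pi\xi$, and $\Ad_AY=AYA^{-1}$.

\subsection{Norms and small divisors}
For a scalar or matrix function $F(\theta)=\sum_{k\in\frac12\Z^d}\hat F(k)e^{2\pi i\la k,\theta\ra}$ and $0<r\le1$, put
$$
|F|_r=\sup_k\|\hat F(k)\|e^{r|k|},\qquad \|F\|_r=\sum_k\|\hat F(k)\|e^{r|k|}.
$$
The second norm is submultiplicative, and
\begin{equation}\label{module}
|BF|_r,\ |FB|_r\le\|B\|_r|F|_r,\qquad \|F\|_{r/2}\le Cr^{-d}|F|_r.
\end{equation}
If $B$ takes values in $SL(2,\R)$, then $\|B^{-1}\|_r=\|B\|_r$, because the adjugate is a linear isometry on $2\times2$ matrices.

For $\alpha\in{\rm DC}(\kappa,\tau)$, the points $\la k,\alpha\ra$ with $|k|\le N$ are $\kappa(2N)^{-\tau}$-separated in $\T$. Ordering them by their distance to $y\in\T$, as in R\"ussmann's estimates \cite{Ru}, gives
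\begin{equation}\label{sum}
\sum_{|k|\le N}\frac1{\max(\dT{y-\la k,\alpha\ra},\delta)}\le C\big(\delta^{-1}+N^\tau\ln 2N\big).
\end{equation}

\subsection{Conjugation and rotation number}
A continuous map $A:\T^d\to SL(2,\R)$ that is homotopic to a constant has a fibered rotation number $\rho(A)\in\T$ over the translation by $\alpha$. We use the following standard facts \cite{H,JM}. The number $\rho(A)$ is continuous in the uniform topology, and $\rho(R_\xi)=\xi$. Say that $B$ has \emph{degree} $n\in\Z^d$ if $B(\theta)R_{-\la n,\theta\ra/2}$ is $\Z^d$-periodic and homotopic to a constant. In that case
\begin{equation}\label{deg}
\rho(A)=\rho\big(B(\cdot+\alpha)^{-1}AB\big)+\la n,\alpha\ra/2.
\end{equation}
Let
$$
S_E^V=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix},\qquad\Omega=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
$$
The function $\rho(E)=\rho(S_E^V)$ is continuous and non-increasing from $\R$ onto $[0,1/2]$. It equals $0$ or $1/2$ when $|E|\geq2+\sup|V|$. We also note that
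\begin{equation}\label{add}
S_E^{V+v}=S_E^V(I+v\Omega).
\end{equation}

\subsection{Aubry duality}
The Fourier transform $u\mapsto\sum_mu_me^{2\pi i\la m,\theta\ra}$ turns $L_x=L_{V,\alpha,x}$ into the operator
\begin{equation}\label{fourier}
g\mapsto e^{2\pi ix}g(\cdot+\alpha)+e^{-2\pi ix}g(\cdot-\alpha)+Vg
\end{equation}
on $L^2(\T^d)$. The spectrum of $L_x$ does not depend on $x$. It coincides with the spectrum of the Schr\"odinger operator with potential $V(\theta+n\alpha)$, for any $\theta$; see \cite{GJLS,JK}. The following passage from reducibility to localization is due to \cite{AYZ,JK}. We include the proof.

\begin{Lemma}\label{dual}
Let $\mathcal R\subset(0,1/2)$ be measurable. Suppose that for each $\varrho\in\mathcal R$ there are $E\in\R$ and a continuous $B$ of degree zero with
\begin{equation}\label{red}
B(\cdot+\alpha)^{-1}S_E^VB=R_\varrho.
\end{equation}
Then $\int_\T\mu_x^{\rm pp}(\R)dx\ge2|\mathcal R|$. If $|\mathcal R|=1/2$, then for almost every $x$ the operator $L_x$ has an orthonormal basis of eigenfunctions. Each of them is a translate of the Fourier coefficient sequence of a linear combination of the entries of some such $B$.
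\end{Lemma}

\begin{proof}
For all but countably many $x$ there is a unique $E(x)$ with $\rho(E(x))=\dT x$. Let $\Pi(x)$ be the projection onto $\ker(L_x-E(x))$. It is measurable in $x$, being the strong limit of $(1+n^2(L_x-E(x))^2)^{-1}$.

Suppose that $\dT x=\varrho\in\mathcal R$. By \eqref{deg}, the energy in \eqref{red} is $E(x)$. Let $w$ be an eigenvector of $R_\varrho$ with eigenvalue $e^{2\pi ix}$. The first component of $Bw$ is then a non-zero eigenfunction of \eqref{fourier}, so $\tr\Pi(x)\ge1$.

If $2x\notin\la\Z^d,\alpha\ra+\Z$, the energies $E(x+\la m,\alpha\ra)$ are distinct. The operator $L_{x+\la m,\alpha\ra}$ is a translate of $L_x$. Hence
$$
1\geq\mu_x^{\rm pp}(\R)\ge\sum_m\mu_x\big(\{E(x+\la m,\alpha\ra)\}\big)=\sum_m\big\la\Pi(x+\la m,\alpha\ra)\e_{-m},\e_{-m}\big\ra .
$$
The last sum has integral $\int\tr\Pi\geq2|\mathcal R|$. If $|\mathcal R|=1/2$, all these inequalities are equalities almost everywhere. Then $\Pi(x)$ has rank one, and $\e_0$ lies in the closed span of the translated eigenfunctions. By translation the same holds for every $\e_m$.
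\end{proof}

\section{Dynamical estimates: almost reducibility}\label{sec3}
In this section $\alpha\in{\rm DC}(\kappa,\tau)$ and $V$ satisfies \eqref{decay}. Constants may depend on $\kappa,\tau,d,s$.

\subsection{Normalization of the constant part}
For a real $2\times2$ matrix $A$, let $\beta(A)=(A_{21}-A_{12})/2$ and let $\Sigma(A)$ be its traceless symmetric part. Put
$$
\nu(A)=2\min\big(|\beta(A)|,\|\Sigma(A)\|\big).
$$
This function is Lipschitz and invariant under conjugation by rotations. It vanishes on rotations and on symmetric matrices. If $A\in SL(2,\R)$ is elliptic, then $\sin^22\pi\rho(A)=\beta(A)^2-\|\Sigma(A)\|^2$. Therefore every $A\in SL(2,\R)$ satisfies
\begin{equation}\label{beta}
\dT{2\rho(A)}\le|\beta(A)|.
\end{equation}

\begin{Lemma}\label{normal}
Let $A\in SL(2,\R)$ and $M\ge2$. There is a positive symmetric $T\in SL(2,\R)$ with $\|T\|^2\le M$ such that $A'=T^{-1}AT$ satisfies $\|A'\|\le\|A\|$ and $\nu(A')\le\nu(A)/M$. Moreover, $A'$ is a rotation, or is symmetric, or lies within $3\nu(A)/M$ of $\pm I$. If $A$ is elliptic, then also
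\begin{equation}\label{ell}
\|T\|^2\le1+\nu(A)/|\sin2\pi\rho(A)|.
\end{equation}
\end{Lemma}

\begin{proof}
After a rotation of coordinates, $A=\left(\begin{smallmatrix}a&b\\c&a\end{smallmatrix}\right)$ with $|b|\ge|c|$, and $\nu(A)=|b|-|c|$. If $b=0$, take $T=I$. Otherwise let $\mu=\min(M,\sqrt{|b/c|})$ and $T={\rm diag}(\mu^{1/2},\mu^{-1/2})$. The new off-diagonal entries are $b'=b/\mu$ and $c'=c\mu$. The Hilbert--Schmidt norm does not increase, and so neither does the operator norm.

If $\mu=\sqrt{|b/c|}$, then $|b'|=|c'|$, and $A'$ is a rotation or is symmetric. If not, then $|c|\le|b|/4$, so $|c'|\le|b'|\le4\nu(A)/(3M)$. In this case $\big||a|-1\big|\le\sqrt{|b'c'|}$ and $|b'|-|c'|\le\nu(A)/M$, which gives the stated bounds. Finally, in the elliptic case $\sqrt{|bc|}=|\sin2\pi\rho(A)|$ and $\mu\le(|c|+\nu(A))/\sqrt{|bc|}$. This is \eqref{ell}.
\end{proof}

\subsection{The KAM step}
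The point of the next lemma is that the error is quadratic in the norm $|\cdot|_r$, although the conjugacy is only controlled in the norm $\|\cdot\|_r$.

\begin{Lemma}\label{kam}
Let $K\ge2$, $N\ge1$ and $A\in SL(2,\R)$. Let $I+F:\T^d\to SL(2,\R)$ satisfy $|F|_{1/N}\le\epsilon$. Suppose that
$$
N^d+\sum_{0<|k|\le KN}\big\|(e^{2\pi i\la k,\alpha\ra}\Ad_{A^{-1}}-1)^{-1}\big\|\le\Lambda,\qquad\Lambda\epsilon\le1.
$$
Then there are $Y:\T^d\to sl(2,\R)$ and $F_+$ such that
$$
e^{-Y(\cdot+\alpha)}A(I+F)e^{Y}=Ae^Z(I+F_+),
$$
where $Z$ is the traceless part of $\hat F(0)$, and
$$
\|Y\|_{1/N}\le2\Lambda\epsilon,\qquad\|Z\|\le2\epsilon,\qquad|F_+|_{1/(KN)}\le C(\Lambda\epsilon+e^{-K})\epsilon .
$$
The constant $C$ depends only on $d$.
\end{Lemma}

\begin{proof}
Let $F^0$ be the traceless part of $F$, and let $G$ be the sum of its Fourier modes with $0<|k|\le KN$. Solve $A^{-1}Y(\cdot+\alpha)A-Y=G$ mode by mode. The solution is real and traceless, and $\|Y\|_{1/N}\le\Lambda|F^0|_{1/N}\le2\Lambda\epsilon$. We obtain
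$$
I+F_+=e^{-Z}e^{-Y-G}(I+F)e^Y.
$$
Put $r=1/(KN)$. By \eqref{module}, each of $Z,G,F$ is at most $2\epsilon$ in the norm $|\cdot|_r$, and each of $Z,G,F,Y$ is at most $C\Lambda\epsilon$ in the norm $\|\cdot\|_r$.

Expand the product in monomials. Those containing only $Y$ cancel. Every other monomial of degree at least two has a factor $Z$, $G$ or $F$. Estimate that factor in $|\cdot|_r$ and the remaining factors in $\|\cdot\|_r$. These monomials then contribute at most $C\Lambda\epsilon^2$ in total.

The linear part is $F-Z-G$. It consists of $\frac12(\tr F)I$ and of the modes of $F^0$ with $|k|>KN$. These modes contribute at most $2e^{1-K}\epsilon$. Since $\det(I+F)=1$, we have $|\tr F|_r=|\det F|_r\le C\Lambda\epsilon^2$.
\end{proof}

\subsection{Almost reducibility}
For a large $K$, put $N_j=K^{2j}$, and let $V_j$ be the sum of the Fourier modes of $V$ with $|k|\le N_j$. The increments $v_j=V_{j+1}-V_j$ satisfy
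\begin{equation}\label{incr}
|v_j|_{1/N_{j+1}}\le3\varepsilon N_j^{-s},\qquad\|v_j\|_{1/N_{j+1}}\le C\varepsilon N_j^{d-s}.
\end{equation}
Assume now that $s>2\tau$, and fix $\tau_1\in(\tau,s-\tau)$. Let $\delta_j=c_0N_j^{-\tau}$. We first choose $c_0=c_0(\kappa,\tau)$ small, then $K$ large, and then $\varepsilon$ small.

\begin{Proposition}\label{ar}
For every $|E|\le3$ and $j\ge0$ there are $B_j$ of degree $n_j$, $A_j\in SL(2,\R)$, $F_j$ and a number $X_j$ such that
$$
B_j(\cdot+\alpha)^{-1}S_E^{V_j}B_j=A_j(I+F_j).
$$
They satisfy $|n_j|\le N_j$, $\|A_j\|\le5$, $\nu(A_j)\le\delta_j$, and
\begin{equation}\label{ind}
\|B_j\|_{1/N_j}^2\le X_j\le\frac2{c_0}N_j^{\tau_1},\qquad|F_j|_{1/N_j}\le\epsilon_j:=\sqrt\varepsilon\,X_jN_j^{-s}.
\end{equation}
\end{Proposition}

\begin{proof}
\textbf{First step.} We have $\nu(S_E^0)\le2$ and $\|S_E^0\|\le4$. Apply Lemma \ref{normal} with $M=X_0=2/c_0$, and take $B_0=T$. By \eqref{add}, $F_0=V_0B_0^{-1}\Omega B_0$, which satisfies \eqref{ind}.

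\textbf{Induction step.} Apply Lemma \ref{normal} to $A_j$ with $M=4K^{2\tau}$. This gives $T_j$ and $A'$ with $\nu(A')\le\delta_{j+1}/4$. The matrix $A'$ is a rotation, or is symmetric, or is within $\delta_{j+1}$ of $\pm I$. There are two cases.

\emph{Non-resonant case:} $A'=R_\xi$, and $\dT{2\xi-\la k,\alpha\ra}\ge\delta_{j+1}$ for all $|k|\le KN_j$, including $k=0$. Put $k_j=0$, $N=N_j$ and $A''=A'$. The map $\Ad_{A''}$ is unitary for the Hilbert--Schmidt product, with eigenvalues $1$ and $e^{\pm4\pi i\xi}$. By \eqref{sum}, we may use
\begin{equation}\label{Lam}
\Lambda=\Lambda_j:=CN_{j+1}^\tau\ln N_{j+1}
\end{equation}
in Lemma \ref{kam}.

\emph{Resonant case:} all other situations. Put $N=KN_j$. If $A'=R_\xi$, choose $|k_j|\le N$ with $\dT{2\xi-\la k_j,\alpha\ra}<\delta_{j+1}$, and put $A''=R_{\xi-\la k_j,\alpha\ra/2}$. If $A'$ is not a rotation, put $k_j=0$ and $A''=A'$. Now $A''$ is symmetric or within $4\delta_{j+1}$ of $\pm I$. For $0<|k|\le KN=N_{j+1}$, the inverse in Lemma \ref{kam} has norm at most $C/\dT{\la k,\alpha\ra}$. In the symmetric case this holds because $\Ad_{A''}$ is self-adjoint and positive. In the other case it follows from a Neumann series, as $c_0$ is small. So \eqref{Lam} is again a valid choice.

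In both cases let $\mathcal Q_j(\theta)=R_{\la k_j,\theta\ra/2}$ and $x_j=\|T_j\|^2\|\mathcal Q_j\|_{1/N}^2\le44K^{2\tau}$. Conjugation by $T_j\mathcal Q_j$ turns $A_j(I+F_j)$ into $A''(I+F)$, where $F$ is $\Z^d$-periodic and $|F|_{1/N}\le x_j\epsilon_j$. Since $\tau+\tau_1<s$, the numbers
\begin{equation}\label{small}
\Lambda_jx_j\epsilon_j\le C_K\sqrt\varepsilon\,N_j^{\tau+\tau_1-s}\ln N_{j+1}
\end{equation}
have an arbitrarily small sum when $\varepsilon$ is small. Lemma \ref{kam} provides $Y_j,Z_j,F_+$. Define
$$
B_{j+1}=B_jT_j\mathcal Q_je^{Y_j},\qquad A_{j+1}=A''e^{Z_j},\qquad X_{j+1}=X_jx_je^{2\|Y_j\|_{1/N}}.
$$
Then $n_{j+1}=n_j+k_j$, so $|n_{j+1}|\le N_{j+1}$. For large $K$ we have $X_{j+1}/X_j\le50K^{2\tau}\le K^{2\tau_1}$. By \eqref{small}, the ratios $\|Z_j\|/\delta_{j+1}$ have a small sum. This gives $\nu(A_{j+1})\le\delta_{j+1}$ and $\|A_{j+1}\|\le4\exp(\sum_{i\le j}\|Z_i\|)\le5$.

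It remains to estimate $F_{j+1}$. By the choice of $K$ and $\varepsilon$,
$$
|F_+|_{1/N_{j+1}}\le\tfrac14K^{-2s}x_j\epsilon_j\le\tfrac14\epsilon_{j+1}.
$$
By \eqref{add}, $I+F_{j+1}=(I+F_+)(I+g)$ with $g=v_jB_{j+1}^{-1}\Omega B_{j+1}$. From \eqref{incr} and $d+\tau_1<s$ we get $|g|_{1/N_{j+1}}\le\epsilon_{j+1}/2$ and $\|g\|_{1/N_{j+1}}\le1$. Now \eqref{module} gives \eqref{ind}.
\end{proof}

\subsection{Reducibility of Schr\"odinger cocycles}
As in \cite{Cai}, we locate the resonant energies by their rotation number.

\begin{Proposition}\label{full}
Let $s>2\tau$ and let $\varepsilon$ be small. For almost every $\varrho\in(0,1/2)$, equation \eqref{red} holds for some $E$ and some $B$ of degree zero such that $\sum_k(1+|k|)^\sigma\|\hat B(k)\|<\infty$ for all $\sigma<s-\tau$.
\end{Proposition}

\begin{proof}
Take $E$ with $\rho(E)=\varrho$, so that $|E|\le3$. Put $\omega_j=2\rho(A_j)+\la n_j,\alpha\ra\in\T$. We have $V_j\to V$ uniformly and $\sup\|F_j\|\le CN_j^d\epsilon_j\to0$, while the $A_j$ stay in a compact set. Thus \eqref{deg} gives $\omega_j\to2\varrho$.

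At step $j$ we have $\omega_{j+1}-\omega_j=2\rho(A''e^{Z_j})-2\rho(A'')$. At a non-resonant step this is $O(\|Z_j\|)$, because $A''$ is a rotation. At a resonant step both terms are $O(\delta_{j+1})$, by \eqref{beta}. Hence $\dT{2\varrho-\omega_j}\le C\delta_{j+1}$ for all $j$. If step $j$ is resonant, it follows that
\begin{equation}\label{strat}
\min_{|n|\le N_{j+1}}\dT{2\varrho-\la n,\alpha\ra}\le CN_{j+1}^{-\tau}.
\end{equation}
The set of such $\varrho$ has measure at most $CN_{j+1}^{d-\tau}$, which is summable. By the Borel--Cantelli lemma, almost every $\varrho$ satisfies \eqref{strat} for only finitely many $j$. Fix such a $\varrho$. In particular $2\varrho\notin\la\Z^d,\alpha\ra+\Z$.

For large $j$ the step is non-resonant, $n_j=n$ is constant, and $2\rho(A_j)\to2\varrho-\la n,\alpha\ra\ne0$. Since $\nu(A_{j+1})\le C\|Z_j\|$, estimate \eqref{ell} gives $\|T_{j+1}-I\|\le C_\varrho\|Z_j\|$. By \eqref{small}, the sequence $X_j$ is therefore bounded. So $\epsilon_j\le C_\varrho N_j^{-s}$, and
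$$
\|B_{j+1}-B_j\|_{1/N_{j+1}}\le C_\varrho N_j^{\tau-s}\ln N_{j+1}.
$$
For $0\leq\sigma<s-\tau$ we have $(1+|k|)^\sigma\le CN^\sigma e^{|k|/N}$. Thus $B_j$ converges to some $B_\infty$ in each of the required weighted norms. The limit conjugates $S_E^V$ to a constant rotation. Take $B=B_\infty R_{-\la n,\cdot\ra/2}$ and apply \eqref{deg}.
\end{proof}

For $\tau<s\le2\tau$ we avoid resonances altogether. We fix the rotation number and adjust the energy, in the spirit of Dinaburg and Sinai \cite{DS}.

\begin{Proposition}\label{part}
Let $s>\tau$ and $\gamma>0$, and let $\varepsilon$ be small, depending also on $\gamma$. Suppose that $\varrho\in(0,1/2)$ satisfies
\begin{equation}\label{dcrho}
\dT{2\varrho-\la k,\alpha\ra}\ge\gamma(1+|k|)^{-\tau}\quad\text{for all }k\in\Z^d.
\end{equation}
Then \eqref{red} holds for some $E$ and some continuous $B$ of degree zero.
\end{Proposition}

\begin{proof}
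Let $E_0=2\cos2\pi\varrho$. Choose a constant $B_0$ with $B_0^{-1}S_{E_0}^0B_0=R_\varrho$ and $\|B_0\|\le C_\gamma$. We construct $E_j,B_j,F_j$ with $\|B_j\|_{1/N_j}\le2\|B_0\|$ and
$$
B_j(\cdot+\alpha)^{-1}S_{E_j}^{V_j}B_j=R_\varrho(I+F_j),\qquad|F_j|_{1/N_j}\le\epsilon_j:=\sqrt\varepsilon N_j^{-s}.
$$
For $j=0$ this follows from \eqref{add}.

Replacing $E_j$ by $E_j+t$ replaces $I+F_j$ by $I+F=(I+F_j)(I-tB_j^{-1}\Omega B_j)$. The number $2\beta(B_j^{-1}\Omega B_j)$ is the squared length of the first row of $B_j$, so it is at least $c_\gamma$. Also $F_j$ is uniformly small. Hence the linear equation $\beta(\hat F(0))=0$ has a solution $|t|\le C_\gamma\epsilon_j$. For this $t$ we have $|F|_{1/N_j}\le C_\gamma\epsilon_j$. Put $E_{j+1}=E_j+t$.

By \eqref{sum} and \eqref{dcrho}, Lemma \ref{kam} applies with $N=N_j$ and $\Lambda_j=C_\gamma N_{j+1}^\tau\ln N_{j+1}$. The matrix $Z$ is symmetric and traceless. On such matrices $\Ad_{R_{-\varrho}}-1$ has an inverse of norm at most $C/\gamma$. So a further constant conjugation, within $C_\gamma\epsilon_j$ of $I$, turns $R_\varrho e^Z$ into $R_\varrho(I+O(\epsilon_j^2))$. Let $B_{j+1}$ be the product of $B_j$ with these two conjugacies. The total error in the norm $|\cdot|_{1/N_{j+1}}$ is at most
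$$
C_\gamma(\Lambda_j\epsilon_j+e^{-K})\epsilon_j\le\epsilon_{j+1}/4,
$$
if $K$ is large and then $\varepsilon$ is small. We add $v_j$ exactly as in Proposition \ref{ar}.

Since $s>\tau$, the sum $\sum_j\Lambda_j\epsilon_j$ is small. Therefore $B_j$ stays close to $B_0$ and converges uniformly, and $E_j$ converges.
\end{proof}

\section{Dynamical estimates: the edge of the spectrum}\label{sec4}
We now assume the hypotheses of Theorem \ref{ext}, with $\alpha\in{\rm DC}(\kappa,\tau)$. Constants may depend on $s,\lambda,\kappa,\tau$. Put $\tau'=\tau+2$ and $U=-V_s/\lambda$. The dual of $-\lambda^{-1}\mathcal L_{s,\lambda,\alpha,x}$ is
$$
(H_\theta\phi)_n=-\phi_{n+1}-\phi_{n-1}+U(\theta+n\alpha)\phi_n.
$$
Let $E_*$ be the minimum of its spectrum, which does not depend on $\theta$.

The function $U$ is even and continuous. Since $|k|^{-s}$ is a constant multiple of $\int_0^\infty t^{s-1}e^{-|k|t}dt$, summing the Poisson kernel shows that
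$$
U'(\theta)=C\sin2\pi\theta\int_0^\infty\frac{t^{s-1}\sinh t}{(\cosh t-\cos2\pi\theta)^2}\,dt,\qquad0<\theta<1.
$$
Thus $|U'(\theta)|\le C\dT\theta^{s-2}$, and $U'\ge c$ on $(0,1/4]$. It follows that
\begin{equation}\label{U}
|U(\theta)-U(\theta')|\le C\min\Big(\dT{\theta-\theta'}^{s-1},\ \dT{\theta-\theta'}\dT{\theta'}^{s-2}\Big).
\end{equation}

For integers $a<b$, we write $(a,b)$ for the set of integers strictly between them. For such an interval $J$, let $H_J$ be the restriction of $H_\theta$ to $J$. Put $G_J=(H_J-E)^{-1}$ and $P_J=\det(H_J-E)$, with $P_\emptyset=1$. By Cramer's rule,
\begin{equation}\label{cramer}
G_{(a,b)}(n,n')=P_{(a,n)}P_{(n',b)}/P_{(a,b)},\qquad a<n\le n'<b.
\end{equation}
If $H_\theta\phi=E\phi$ at the sites of $J=(a,b)$ and $P_J\neq0$, then
\begin{equation}\label{poisson}
\phi_n=G_J(a+1,n)\phi_a+G_J(n,b-1)\phi_b,\qquad n\in J.
\end{equation}

\subsection{Intervals that avoid the cusp}
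\begin{Lemma}\label{gap}
There is $c_1>0$ such that, if $\dT{\theta+n\alpha}\ge t>0$ for all $n\in J$, then $H_J\ge E_*+c_1t^s$.
\end{Lemma}

\begin{proof}
Let $\phi$ be a unit vector supported in $J$. For $y\in\T$ put
$$
f(y)=\la(H_{\theta+y}-E_*)\phi,\phi\ra={\rm const}+\sum_{n\in J}|\phi_n|^2U(y+\theta+n\alpha).
$$
Then $f\ge0$ on all of $\T$. Let $\mathcal A$ be the Fourier multiplier with symbol $|k|^s$. By the definition of $V_s$, we have $\mathcal AU=(1-\boldsymbol\delta)/\lambda$, where $\boldsymbol\delta$ is the Dirac mass at $0$. Hence $\mathcal Af=1/\lambda$ on $\{\dT y<t\}$, in the sense of distributions.

For smooth $g$ we have $\mathcal Ag=-g''/(4\pi^2)$ if $s=2$, and
$$
\mathcal Ag(y)=c_s\int_0^\infty\frac{2g(y)-g(y+v)-g(y-v)}{v^{1+s}}\,dv,\qquad c_s>0,
$$
if $s<2$. In both cases $\mathcal Ag\le0$ at a global minimum of $g$.

Take a smooth $0\le\chi\le1$, supported in $\{\dT y\le t/2\}$, with $\chi(0)=1$ and $|\chi''|\le Ct^{-2}$. The same formulas give $|\mathcal A\chi|\le C_0t^{-s}$. Let $\tilde f\geq0$ be a mollification of $f$ at a scale less than $t/2$, and put $g=\tilde f-t^s\chi/(2C_0\lambda)$. On the support of $\chi$ we have $\mathcal Ag>0$. So $g$ attains its minimum outside that support, and therefore $g\ge0$. In particular $\tilde f(0)\ge t^s/(2C_0\lambda)$. Now let $\tilde f\to f$.
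\end{proof}

\begin{Lemma}\label{barrier}
There are arbitrarily large integers $Q$ with the following property. Put $t_0=Q^{-2\tau'}$ and $\eta_0=\frac12c_1(t_0/2)^s$. If $|E-E_*|\le\eta_0$ and $\dT{\theta+n\alpha}\ge t_0/2$ on an interval $J$, then
$$
H_J-E\ge\eta_0,\qquad P_J\ge Q^{-C}e^{4|J|/Q}.
$$
The constant $C$ does not depend on $Q$.
\end{Lemma}

\begin{proof}
The first bound follows from Lemma \ref{gap}. Together with \eqref{cramer}, it gives
\begin{equation}\label{cut}
P_{(a,b)}\ge\eta_0,\qquad P_{(a,b)}\ge\eta_0P_{(a,p)}P_{(p,b)}
\end{equation}
for every $(a,b)\subset J$ and $p\in(a,b)$.

Let $q<Q$ be consecutive continued fraction denominators of $\alpha$. Then $1/(2Q)<\dT{q\alpha}<1/Q$ and $\ln Q\le C\ln q$. By \eqref{khin} and the best approximation property, we can make $Qq^{-s/2}/\ln Q$ arbitrarily large.

The sequence $q(\theta+n\alpha)$ moves around $\T$ in steps of length $\dT{q\alpha}$. So any $Q+1$ consecutive sites include one with $\dT{q(\theta+n\alpha)}\ge1/5$. At this site and at the next $\lfloor Q/10\rfloor$ sites we have $\dT{\theta+n\alpha}\ge1/(10q)$. Call such an interval a window.

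On a window $J'$, Lemma \ref{gap} gives $H_{J'}-E\ge g:=\frac12c_1(10q)^{-s}$. We use the Combes--Thomas argument with $\zeta=\sqrt g/2$. The real part of $e^{\zeta n}(H_{J'}-E)e^{-\zeta n}$ is at least $g-2(\cosh\zeta-1)\ge g/2$. By \eqref{cramer}, for a suitable large $Q$,
$$
P_{J'}\ge\tfrac g2\,e^{\zeta\lfloor Q/10\rfloor}\ge e^8\eta_0^{-3}.
$$

The interval $J$ contains $M=\lfloor|J|/(2Q)\rfloor$ disjoint blocks of $2Q$ sites. Each block contains a window together with its two neighboring sites. Cut $J$ at these $2M$ neighbors. This leaves $M$ windows and $M+1$ other intervals, possibly empty. By \eqref{cut}, $P_J\ge\eta_0^{3M+1}(e^8\eta_0^{-3})^M=\eta_0e^{8M}$, which gives the claim.
\end{proof}

\subsection{Decay between resonant sites}
Define
$$
\Theta=\big\{h\in[0,1/4]:\ \dT{2h+n\alpha}\ge\tfrac\kappa2|n|^{-\tau'}\text{ for all }n\ne0\big\}.
$$
Note that $0\in\Theta$. If some $h\le t$ violates the condition at $n$, then $|n|\ge(\kappa/4t)^{1/\tau}$. Summing over these $n$ gives
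\begin{equation}\label{dens}
\big|[0,t]\setminus\Theta\big|\le Ct^{1+1/\tau}.
\end{equation}

Fix $h\in\Theta$. For a phase $\theta$, put $D_n=\min_\pm\dT{\theta+n\alpha\pm h}$. If $n\ne n'$, then $D_n+D_{n'}\ge\frac\kappa2|n-n'|^{-\tau'}$. Thus
\begin{equation}\label{sep}
n\ne n',\quad D_n,D_{n'}\le u\quad\Longrightarrow\quad|n-n'|\ge cu^{-1/\tau'}.
\end{equation}
For a non-empty interval $J=(a,b)$, let $D(J)=\min_{n\in J}D_n$. We use three definitions.
\begin{itemize}
\item A \emph{pivot} of $J$ is a site $p\in J$ with $D_p=D(J)$.
\item $J$ is \emph{admissible} if $D_a,D_b\le D(J)$. Then $D(J)>0$, and cutting $J$ at a pivot leaves two intervals that are admissible or empty.
\item An admissible $J$ is \emph{good} at the energy $E$ if
\begin{equation}\label{good}
|P_{(a',b')}|\ge c_2D_p^2\,|P_{(a',p)}P_{(p,b')}|,\qquad c_2=\min(1,c_1/8),
\end{equation}
for every admissible $(a',b')\subset J$ and each of its pivots $p$. By induction on the length, all these determinants are then non-zero.
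\end{itemize}

\begin{Lemma}\label{green}
One can fix $Q$ in Lemma \ref{barrier} so that the following holds. Let $h\le t_0/2$ and $|E-E_*|\le\eta_0$. If $J=(a,b)$ is good and $D_a,D_b<t_0$, then for $n\in J$
$$
|G_J(a+1,n)|\le C_1e^{-(n-a)/Q},\qquad|G_J(n,b-1)|\le C_1e^{-(b-n)/Q}.
$$
The constant $C_1\geq1$ does not depend on $h,\theta,E,J$.
\end{Lemma}

\begin{proof}
Call a site deep if $D_n<t_0$. At the other sites $\dT{\theta+n\alpha}\ge t_0/2$. Cut $J$ at a pivot, then cut the pieces at their pivots, and continue as long as the piece contains a deep site. Each deep $p\in J$ is used to cut exactly one interval $J_p=(a_p,b_p)$. Every interval that appears is admissible and has deep endpoints.

Let $J'$ be one of these intervals, and let $w=|J'|+1$. We count its deep sites as in Siegel's lemma \cite{Sie}. Let $D^{(1)}\le\dots\le D^{(M)}$ be their values of $D_n$. By admissibility, the endpoints have $D_n\le D^{(1)}$. So \eqref{sep} gives
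$$
M+1\le Cw/Q^2,\qquad D^{(i)}\ge c(i/w)^{\tau'}.
$$
Hence $\sum_i\ln(1/D^{(i)})\le CwQ^{-2}\ln Q$. Use \eqref{good} at each cut, and Lemma \ref{barrier} on the $M+1$ final pieces. For large $Q$ we obtain
\begin{equation}\label{det}
\ln|P_{J'}|\ge4(w-M-1)/Q-CwQ^{-2}\ln Q\ge3w/Q.
\end{equation}

Now let $p$ be deep and $w=p-a_p$. By \eqref{sep}, $w\ge cQ^2$ and $D_p\ge cw^{-\tau'}$. So \eqref{cramer}, \eqref{good} and \eqref{det} give, for large $Q$,
$$
|G_{J_p}(a_p+1,p)|\le Cw^{2\tau'}e^{-3w/Q}\le\tfrac12e^{-(p-a_p)/Q}.
$$
In the same way $|G_{J_p}(p,b_p-1)|\le\frac12$.

Let $\phi_n=G_J(a+1,n)$ on $J$, with $\phi_a=1$ and $\phi_b=0$. This solves the equation on $J$. Apply \eqref{poisson} to the intervals $J_p$ in the order in which they were cut. By induction, $|\phi_p|\le e^{-(p-a)/Q}$ at all deep sites.

Any other site $n$ lies in a final piece $J'=(p,p')$. There $\|G_{J'}\|\le1/\eta_0$ and $G_{J'}(p+1,n)=G_{J'}(n,n)/P_{(p,n)}$. Lemma \ref{barrier} and \eqref{poisson} now give the first bound. The second one is symmetric.
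\end{proof}

From now on $Q$ is fixed. Constants may depend on $Q$, but not on $h$.

\subsection{Quasimodes}
A \emph{quasimode} at $(\theta,E)$, with \emph{defect} $\Gamma\in\R$ and \emph{error} $\zeta$, is a real sequence $\phi$ such that
$$
\phi_0=1,\qquad|\phi_n|\le C_1e^{-|n|/Q},\qquad\|(H_\theta-E)\phi-\Gamma\e_0\|_{\ell^2}\le\zeta.
$$
Let $\phi,\phi'$ be quasimodes at $(\theta,E)$ and $(\theta',E')$. Pairing each equation with the other sequence gives
\begin{equation}\label{comp}
\Gamma-\Gamma'=\Delta-(E-E')\la\phi,\phi'\ra+O(\zeta+\zeta'),
\end{equation}
where
$$
\Delta=\sum_n\big(U(\theta+n\alpha)-U(\theta'+n\alpha)\big)\phi_n\phi_n'.
$$

Quasimodes arise as follows. Let $h,E$ be as in Lemma \ref{green}. Suppose that $(a,0)$ and $(0,b)$ are good, and that $D_a,D_0,D_b\le u$ with $u$ small. Let $\phi$ equal $1$ at $0$, vanish outside $(a,b)$, and solve the equation on both intervals. By Lemma \ref{green} and \eqref{sep}, it is a quasimode with
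\begin{equation}\label{qm}
\Gamma=\frac{P_{(a,b)}}{P_{(a,0)}P_{(0,b)}},\qquad\zeta=|\phi_{a+1}|+|\phi_{b-1}|\le u^5.
\end{equation}

\begin{Lemma}\label{ground}
There is an even quasimode $\phi^*$ at $(0,E_*)$ whose defect and error are both zero.
\end{Lemma}

\begin{proof}
Take $h=0$ and $E=E_*$. By Lemma \ref{gap} and \eqref{cramer}, every admissible interval is good. Given a small $u$ and a phase with $\dT\theta<u$, let $a<0<b$ be the nearest sites with $D_n<u$, and form the quasimode \eqref{qm}. For $\theta=0$ it is even. Along a sequence $u\to0$, these even quasimodes converge to some $\phi^*$ with $(H_0-E_*)\phi^*=\Gamma^*\e_0$. By \eqref{comp} and \eqref{U}, the defects tend to $\Gamma^*$ as $u\to0$, uniformly in $\dT\theta<u$.

Suppose that $\Gamma^*\ne0$. Split $\Z$ into the set of sites with $\dT{n\alpha}<u$ and its complement. The restriction of $H_0-E_*$ to the complement is at least $c_1u^s$. The Schur complement on the first set is tridiagonal. Its diagonal entries are the above defects, at the phases $n\alpha$, and its off-diagonal entries are at most $u^5$ in modulus. For small $u$ it is boundedly invertible. Then so is $H_0-E_*$, which contradicts the definition of $E_*$.
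\end{proof}

\begin{Lemma}\label{slope}
There is $\eta_1>0$ with the following property. Let $\phi,\phi'$ be quasimodes with $\theta,\theta'\in[0,\eta_1]$ and $\theta'\in\Theta$, and let $|E-E_*|,|E'-E_*|,\zeta,\zeta'\le\eta_1$. Then
$$
\la\phi,\phi'\ra\ge\tfrac12,\qquad|\Delta|\ge c|\theta-\theta'|.
$$
\end{Lemma}

\begin{proof}
Consider any sequence of such pairs with $\eta_1\to0$. A limit point of $\phi$ or $\phi'$ decays, equals $1$ at $0$, and solves $H_0\phi=E_*\phi$ away from $0$. By constancy of the Wronskian, a decaying solution on a half-line is unique up to a factor. Hence $\phi$ and $\phi'$ both tend to $\phi^*$, and $\la\phi,\phi'\ra\to\|\phi^*\|^2\ge1$.

Suppose that $\theta\ne\theta'$, and divide $\Delta$ by $\theta-\theta'$. The term $n=0$ is at least $c$, because $U'\ge c$ on $(0,1/4]$. For $n\ne0$ we have
$$
\dT{\theta'+n\alpha}\ge\tfrac12\dT{2\theta'+2n\alpha}\ge c|n|^{-\tau'}.
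$$
By \eqref{U}, the $n$-th difference quotient of $U$ is at most $C|n|^{\tau'}$ in modulus. It tends to $U'(n\alpha)$. By dominated convergence, the sum over $n\ne0$ tends to $\sum_{n\ne0}U'(n\alpha)(\phi_n^*)^2$. This vanishes, because $U'$ is odd and $\phi^*$ is even.
\end{proof}

\subsection{Eigenfunctions near the edge}
\begin{Proposition}\label{eig}
Let $h_0>0$ be small and $\Theta_0=\Theta\cap(0,h_0]$. For each $h\in\Theta_0$, the operator $H_h$ has an eigenvalue $E(h)$ with a real eigenfunction $\phi^h$ such that
$$
\phi_0^h=1,\qquad|\phi_n^h|\le C_1e^{-|n|/Q},\qquad|E(h)-E_*|\le Ch^{s-1}.
$$
Both are continuous in $h$, and $|E(h)-E(h')|\ge c|h-h'|$ on $\Theta_0$.
\end{Proposition}

\begin{proof}
Put $u_j=2^{-j}h^{(s-1)/4}$, so that $h\le u_0^4$. We construct energies $E_j$ and quasimodes $\psi^j$ at $(h,E_j)$ with defect zero and error at most $Cu_j^4$, such that $|E_{j+1}-E_j|\le Cu_j^4$. We start with $E_0=E_*$ and $\psi^0=\phi^*$, which is allowed by \eqref{U}. Suppose that $E_j$ and $\psi^j$ are given. In particular $|E_j-E_*|\le u_0^3$.

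\textbf{Step 1.} \emph{If $|E-E_j|\le u_j^3$, then for every phase $\theta$, every admissible $J$ with $D:=D(J)\ge u_j$ is good.}

We use induction on $|J|$. The proper admissible subintervals of $J$ are good, so it suffices to check \eqref{good} for $J$ itself at a pivot $p$.

If $D\ge u_0$, then $\dT{\theta+n\alpha}\ge D/2$ on $J$. Lemma \ref{gap} gives
$$
H_J-E\ge c_1D^2/4-2u_0^3\ge c_2D^2,
$$
and \eqref{good} follows from \eqref{cramer}.

Now let $D<u_0$. The symmetry $(\theta,n)\mapsto(-\theta,-n)$ preserves both the operator and the numbers $D_n$. After a translation and possibly this reflection, we have $p=0$, $\theta\in[0,2u_0]$ and $D=|\theta-h|$. Both halves of $J$ are good, so \eqref{qm} gives a quasimode at $(\theta,E)$ with error at most $D^5$. Compare it with $\psi^j$, using \eqref{comp} and Lemma \ref{slope}. Since $u_j\le D$, its defect satisfies
$$
|\Gamma|\ge cD-CD^3\ge c_2D^2.
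$$
This is \eqref{good}.

\textbf{Step 2.} Take $\theta=h$, so that $D_0=0$. Let $a<0<b$ be the nearest sites with $D_n<u_j$. By Step 1, the intervals $(a,0)$ and $(0,b)$ are good for $|E-E_j|\le u_j^3$. So \eqref{qm} gives quasimodes $\phi$ with error at most $u_j^5\le u_{j+1}^4$, whose defect $\Gamma(E)$ is continuous in $E$. By \eqref{comp} and Lemma \ref{slope},
$$
\Gamma(E)=-(E-E_j)\la\phi,\psi^j\ra+O(u_j^4),\qquad\la\phi,\psi^j\ra\ge\tfrac12.
$$
Thus $\Gamma$ vanishes at some $E_{j+1}$ with $|E_{j+1}-E_j|\le Cu_j^4$. Let $\psi^{j+1}$ be the corresponding quasimode. This completes the construction.

Let $E(h)=\lim E_j$, and let $\phi^h$ be a limit point of the $\psi^j$. These are an eigenvalue and an eigenfunction with the stated bounds. For $h,h'\in\Theta_0$, identity \eqref{comp} reads $(E(h)-E(h'))\la\phi^h,\phi^{h'}\ra=\Delta$. By Lemma \ref{slope} and \eqref{U},
$$
c|h-h'|\le|E(h)-E(h')|\le C|h-h'|^{s-1}.
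$$
The continuity of $\phi^h$ follows from the uniform decay and the simplicity of the eigenvalues.
\end{proof}

\section{Spectral application: localization and extended states}

\subsection{Proof of Theorem \ref{loc}}
Part (1) follows from Proposition \ref{full} and Lemma \ref{dual}. For part (2), the set of $\varrho$ violating \eqref{dcrho} has measure at most $C\gamma$, because $\tau>d$. Choose $\gamma$ small in terms of $\eta$, and apply Proposition \ref{part} and Lemma \ref{dual}. \qed

\subsection{Proof of Theorem \ref{ext}}
We use an explicit form of the principle that dual eigenfunctions produce absolutely continuous spectrum \cite{GJLS}. This form works for every $x$. By \eqref{fourier}, the operator $-\lambda^{-1}\mathcal L_{s,\lambda,\alpha,x}$ is unitarily equivalent to
$$
\widetilde Lg=-e^{2\pi ix}g(\cdot+\alpha)-e^{-2\pi ix}g(\cdot-\alpha)+Ug
$$
on $L^2(\T)$, and the minimum of its spectrum is $E_*$. Let $\varphi^h=\phi^h/\|\phi^h\|$. For $f\in L^2(\Theta_0)$, extended by zero to $\T$, define
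$$
(Wf)(\theta)=\sum_{n\in\Z}e^{-2\pi inx}f(\theta-n\alpha)\,\varphi_n^{\theta-n\alpha}.
$$
The series converges absolutely in $L^2$, because $\sum_n\sup_h|\varphi_n^h|<\infty$. The equation $H_h\varphi^h=E(h)\varphi^h$ gives $\widetilde LWf=W(E(\cdot)f)$. Moreover,
$$
\|Wf\|^2=\sum_{k\in\Z}e^{-2\pi ikx}\int f(h)\overline{f(h+k\alpha)}\sum_n\varphi_n^h\,\varphi_{n-k}^{h+k\alpha}\,dh.
$$
For $k\ne0$, the inner sum is the scalar product of two eigenfunctions of $H_h$, with eigenvalues $E(h)$ and $E(h+k\alpha)$. These are distinct by Proposition \ref{eig}, so the sum vanishes. Hence $W$ is an isometry.

Therefore $\widetilde L$ has an invariant subspace on which it is unitarily equivalent to multiplication by $E(\cdot)$ on $L^2(\Theta_0)$. The function $E(\cdot)$ has a Lipschitz inverse, so this multiplication operator is purely absolutely continuous. By \eqref{dens}, $\Theta_0$ has positive measure in every neighborhood of $0$. Since $E(h)\to E_*$ as $h\to0$, the point $E_*$ belongs to the absolutely continuous spectrum of $\widetilde L$. \qed

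\subsection{Proof of Theorem \ref{main}}
Almost every $\alpha$ is Diophantine with each exponent $\tau>1$ and satisfies \eqref{khin} for all $1<s\le2$; see Remark \ref{remk}. The function $V_s/\lambda$ satisfies \eqref{decay} with $\varepsilon=2^s/\lambda$.

If $s>2$, choose $\tau\in(1,s/2)$ and apply Theorem \ref{loc}(1). If $1<s\le2$, Theorem \ref{ext} gives the absolutely continuous spectrum. For large $\lambda$, Theorem \ref{loc}(2) with $\tau\in(1,s)$ gives eigenvalues for a set of phases of positive measure. This set is invariant under $x\mapsto x+\alpha$, so it has full measure. \qed

\medskip
We close with the limits of these results. Localization is proved for almost every phase. We do not obtain the arithmetic description of the phases or the dynamical localization that \cite{SW,CLSW} give at large exponents. We do not decide the case $s=2$ for frequencies violating \eqref{khin}, such as the golden mean. For $d\ge2$, Theorem \ref{loc} gives localization for $s>2d$ and almost every frequency, but we have proved this threshold to be sharp only for $d=1$.

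\begin{thebibliography}{99}

\bibitem{AM} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993), 245--278.

\bibitem{AYZ} A. Avila, J. You and Q. Zhou, Sharp phase transitions for the almost Mathieu operator, Duke Math. J. 166 (2017), 2697--2718.

\bibitem{BPWD} J. Biddle, D. J. Priour, B. Wang and S. Das Sarma, Localization in one-dimensional lattices with non-nearest-neighbor hopping: generalized Anderson and Aubry--Andr\'e models, Phys. Rev. B 83 (2011), 075105.

\bibitem{BJ} J. Bourgain and S. Jitomirskaya, Absolutely continuous spectrum for 1D quasiperiodic operators, Invent. Math. 148 (2002), 453--463.

\bibitem{Cai} A. Cai, The absolutely continuous spectrum of finitely differentiable quasi-periodic Schr\"odinger operators, arXiv:2103.15525.

\bibitem{CCYZ} A. Cai, C. Chavaudret, J. You and Q. Zhou, Sharp H\"older continuity of the Lyapunov exponent of finitely differentiable quasi-periodic cocycles, Math. Z. 291 (2019), 931--958.

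\bibitem{CG} A. Cai and L. Ge, Reducibility of finitely differentiable quasi-periodic cocycles and its spectral applications, arXiv:1712.09041.

\bibitem{CLSW} A. Cai, H. Lv, Y. Shan and X. Wang, Arithmetic $k$-polynomial dynamical localization for $k$ power-law quasi-periodic long-range operators on $\ell^2(\Z^d)$, arXiv:2609.26012.

\bibitem{CSW} H. Cao, Y. Shi and P. Wang, Localization for Lipschitz monotone quasi-periodic operators with power-law hopping, arXiv:2611.17799.

\bibitem{CD} V. Chulaevsky and E. Dinaburg, Methods of KAM-theory for long-range quasi-periodic operators on $\Z^\nu$. Pure point spectrum, Comm. Math. Phys. 153 (1993), 559--577.

\bibitem{Deng} X. Deng, S. Ray, S. Sinha, G. V. Shlyapnikov and L. Santos, One-dimensional quasicrystals with power-law hopping, Phys. Rev. Lett. 123 (2019), 025301.

\bibitem{DS} E. Dinaburg and Ya. Sinai, The one-dimensional Schr\"odinger equation with a quasiperiodic potential, Funct. Anal. Appl. 9 (1975), 279--289.

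\bibitem{Eli92} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, Comm. Math. Phys. 146 (1992), 447--482.

\bibitem{FSW} J. Fr\"ohlich, T. Spencer and P. Wittwer, Localization for a class of one dimensional quasi-periodic Schr\"odinger operators, Comm. Math. Phys. 132 (1990), 5--25.

\bibitem{GJLS} A. Gordon, S. Jitomirskaya, Y. Last and B. Simon, Duality and singular continuous spectrum in the almost Mathieu equation, Acta Math. 178 (1997), 169--183.

\bibitem{H} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, Comment. Math. Helv. 58 (1983), 453--502.

\bibitem{J} S. Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, Ann. of Math. 150 (1999), 1159--1175.

\bibitem{JK} S. Jitomirskaya and I. Kachkovskiy, $L^2$-reducibility and localization for quasiperiodic operators, Math. Res. Lett. 23 (2016), 431--444.

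\bibitem{JM} R. Johnson and J. Moser, The rotation number for almost periodic potentials, Comm. Math. Phys. 84 (1982), 403--438.

\bibitem{Ru} H. R\"ussmann, On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus, Lecture Notes in Phys. 38, Springer, 1975, 598--624.

\bibitem{Shi} Y. Shi, Localization for almost-periodic operators with power-law long-range hopping: a Nash--Moser iteration type reducibility approach, Comm. Math. Phys. 402 (2023), 1765--1806.

\bibitem{SW} Y. Shi and L. Wen, Green's function estimates for quasi-periodic operators on $\Z^d$ with power-law long-range hopping, arXiv:2408.01913.

\bibitem{Sie} C. L. Siegel, Iteration of analytic functions, Ann. of Math. 43 (1942), 607--612.

\bibitem{Sinai} Ya. Sinai, Anderson localization for one-dimensional difference Schr\"odinger operator with quasiperiodic potential, J. Stat. Phys. 46 (1987), 861--909.

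\end{thebibliography}

\end{document}
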